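\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bM}{{\mathbb M}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
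\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{hypothesis*}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Evans function, inertia and Kerr black holes with Proca hair}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 83C57, 47J15; Secondary 35Q75, 47B50}

\begin{abstract}
We prove that every rotating subextremal Kerr black hole is a limit of stationary, asymptotically flat black holes carrying a nontrivial massive complex vector (Proca) field. For each azimuthal number $m\neq0$ there are infinitely many such branches. We also prove that the Proca equation on each of these Kerr spacetimes has exponentially growing solutions for an open set of field masses. Both phenomena were known from numerical and formal computations.

The two results come from one symmetric Evans matrix. Its determinant vanishes at stationary bound states, its number of negative eigenvalues counts the growing modes, and each jump of this number forces a bifurcation. We need no separation of the Proca equation, no smallness of the spin and no simplicity of eigenvalues.
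\end{abstract}

\maketitle

\section{From no-hair theorems to vector clouds}

The no-hair conjecture predicts that a stationary black hole cannot support fields other than those tied to conserved charges. Bekenstein \cite{Bek} confirmed this for a massive vector field which shares the symmetries of the metric. A complex field can evade his assumption. If it depends on time and azimuth through a factor $e^{i(m\varphi-\omega t)}$, its energy-momentum tensor is still stationary and axisymmetric. If moreover $\omega=m\Omega$, where $\Omega$ is the angular velocity of the horizon, then no energy enters the black hole. Bound states of this kind are called \emph{clouds}. They are expected to mark both the onset of the superradiant instability and the start of new families of black holes.

For scalar fields this picture is established. Clouds were found by Hod \cite{Hod}, and the nonlinear solutions were computed by Herdeiro and Radu \cite{HR}. Shlapentokh-Rothman \cite{SR} proved the linear instability, and Chodosh and Shlapentokh-Rothman \cite{CSR} proved that solutions of the Einstein--Klein--Gordon equations bifurcate from Kerr. These two theorems are the closest earlier results to ours.

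For vector fields the instability is much faster, and it is used in searches for ultralight particles. It has been studied by expansions and simulations \cite{Pani,EP}, and numerically through a separable ansatz \cite{FKKS,Dol}. Black holes with Proca hair were computed by Herdeiro, Radu and R\'unarsson \cite{HRR}, see also \cite{San}. To our knowledge, neither their existence nor the instability has been proved for any nonzero spin. The scalar arguments do not carry over directly: the Proca field obeys a constrained system with an indefinite action, and nothing is known a priori about the multiplicity of its bound states.

We get around this with a Morse index count, which we express through a reduction modeled on that of P\"otzsche and Skiba \cite{PS}. They reduce a path of Fredholm differential operators to a finite-dimensional space which is transversal along the whole path. The parity of the path then becomes the product of the signs of an Evans determinant at the two endpoints, and a sign change implies bifurcation without any information on the crossing. We carry out such a reduction for the stationary Proca operator, with the field mass $\mu$ as parameter. In our setting the resulting matrix is symmetric, so we can retain its number $n(\mu)$ of negative eigenvalues, of which the parity is the residue modulo $2$. Both ends of the path are accessible: $n(\mu)=0$ for large $\mu$, whereas the Newtonian tail of the metric gives $n(\mu)\to\infty$ as $\mu\searrow\abs m\Omega$.

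This settles both problems for all Kerr parameters $0<a<M$ and all $m\neq0$. By Thm.~\ref{thmhair}, there are masses $\mu_j\searrow\abs m\Omega$ at which analytic curves of black holes with Proca hair branch off. By Thm.~\ref{thminst}, for $\mu>\abs m\Omega$ outside a discrete set the number of growing modes equals $n(\mu)$.

Several further tools are borrowed. Complex Euclidean sections of rotating black holes appear in \cite{BMY}, and elliptic formulations of the stationary Einstein equations of the kind used here in \cite{AKW,CDK}. The elimination of the scalar potential is a saddle point reduction \cite{AZ}. Counting unstable modes by a Morse index is classical \cite{KP}; see \cite{GGH} for Klein--Gordon equations with indefinite energy. Unique continuation from a bifurcation sphere was exploited in \cite{IK}.

Sect.~\ref{sec2} writes the Einstein--Proca equations as an operator equation. Sect.~\ref{sec3} constructs the Evans matrix and determines its inertia at both ends. The hairy black holes are obtained in Sect.~\ref{sec4} and the instability in Sect.~\ref{sec5}. Sect.~\ref{sec6} lists what remains open, and App.~\ref{appA} states three results quoted from the literature.

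\subsection*{Notation}
We write $\cL$ for Lie derivatives, $\delta_g$ for the formal adjoint of $d$ with respect to a metric $g$, and $\abs F_g^2=\frac12F_{ab}\bar F^{ab}$ for $2$-forms. The Morse index $\ind$ of a quadratic form is the largest dimension of a subspace on which it is negative definite. The same letter denotes a quadratic form and its polarization.

\section{The Einstein--Proca equations and Fredholm theory}\label{sec2}

For a Lorentzian metric $g$, a complex $1$-form $A$ with $F=dA$, and a mass $\mu>0$, the Einstein--Proca equations read
\begin{equation}\tag{$EP_\mu$}\label{EP}
\Ein(g)=\cT(g,A),\qquad \delta_gdA+\mu^2A=0,
\end{equation}
where $\cT_{ab}=\re(F_{ac}\bar F_b{}^c+\mu^2A_a\bar A_b)-\frac12(\abs F_g^2+\mu^2\abs A_g^2)g_{ab}$.

\begin{hypothesis*}[$\mathbf{H_0}$]
The numbers $0<a<M$, $m\in\Z\setminus\{0\}$ and $\epsilon\in\{-1,1\}$ are fixed.
\end{hypothesis*}

Let $(t,r,\theta,\varphi)$ be Boyer--Lindquist coordinates and put
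\[
\Sigma=r^2+a^2\cos^2\theta,\quad \Delta=r^2-2Mr+a^2,\quad \Upsilon=(r^2+a^2)^2-a^2\Delta\sin^2\theta.
\]
With the larger zero $r_+$ of $\Delta$ we set
\[
\Omega=\frac a{r_+^2+a^2},\qquad \kappa=\frac{r_+-M}{r_+^2+a^2},\qquad \omega=m\Omega,\qquad \rho=\sqrt{r-r_+}.
\]
From now on we use the corotating angle $\phi=\varphi-\Omega t$. The Kerr metric is
\begin{gather*}
g_*=-N^2dt^2+\ell^2(d\phi+w\,dt)^2+\Sigma\Bigl(\frac{dr^2}\Delta+d\theta^2\Bigr),\\
N^2=\frac{\Delta\Sigma}\Upsilon,\qquad \ell^2=\frac{\Upsilon\sin^2\theta}\Sigma,\qquad w=\Omega-\frac{2Mar}\Upsilon.
\end{gather*}
In these coordinates $K=\partial_t$ generates the horizon, and $\eta=\partial_\phi$ is the axial Killing field. Let $\gamma$ be the metric induced on $\cC=\{t=0,\ r>r_+\}$. The functions $N^2/\rho^2>0$ and $w/\rho^2$ are smooth up to $r=r_+$, and as $r\to\infty$,
\begin{equation}\label{tail}
N^{-2}=1+\frac{2M}r+O(r^{-2}),\qquad w=\Omega+O(r^{-3}),\qquad \ell\abs{dw}=O(r^{-3}).
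\end{equation}
By \emph{frame components} we mean components in an orthonormal coframe of $g_*$ containing $N\,dt$ and $\ell(d\phi+w\,dt)$. Their Euclidean norm is denoted by $\abs{\,\cdot\,}$. Operators without a subscript refer to $g_*$.

\subsection*{Regular tensors}
Let $\bM=\R^2\times S^2$, with polar coordinates $(\rho,\tau)$ on $\R^2$. By the choice of $\kappa$, the Riemannian metric $\hat g=\kappa^{-2}N^2d\tau^2+\gamma$ is analytic on $\bM$. If $\cL_KS=0$, then the substitution $dt=-i\kappa^{-1}d\tau$ turns the tensor $S$ into a complex tensor $S^E$ on $\bM\setminus\{\rho=0\}$. We call $S$ \emph{regular} if $S^E$ extends smoothly to $\bM$.

Smooth $\tau$-invariant tensors on $\bM$ are built from $d(\rho^2)$, $\rho^2d\tau$, $(d\rho)^2+\rho^2d\tau^2$, $\rho\,d\rho\wedge d\tau$ and tensors on $S^2$, with coefficients smooth in $\rho^2$. Hence regular tensors extend smoothly across the bifurcate horizon in the Kruskal coordinates
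\begin{equation}\label{kruskal}
x_0=\rho\sinh\kappa t,\qquad x_1=\rho\cosh\kappa t .
\end{equation}
There $K=\kappa(x_1\partial_{x_0}+x_0\partial_{x_1})$. So every regular metric near $g_*$ has the bifurcate Killing horizon $\{x_1=\pm x_0\}$ with generator $K$ and surface gravity $\kappa$.

The map $\alpha\mapsto\alpha-i\kappa^{-1}w\,\alpha(\eta)\,d\tau$ is an analytic automorphism of the complexified cotangent bundle of $\bM$, and it takes $\hat g$ to $g_*^E$. Let $S^\flat$ be the preimage of $S^E$ under it. Then $\abs{S^\flat}_{\hat g}=\abs S$. All Sobolev norms of $S$ are those of $S^\flat$ on $(\bM,\hat g)$. Since $dV_{\hat g}=\kappa^{-1}N\,d\tau\,dV_\gamma$, integrals over $\cC$ against $N\,dV_\gamma$ are integrals over $\bM$ up to a constant, and integration by parts produces no term at the horizon.

\begin{lemma}[ellipticity]\label{lemell}
If $\cL_KS=0$ and $\cL_\eta S=ikS$, then $(\nabla^*\nabla S)^\flat$ equals $\nabla_{\hat g}^*\nabla_{\hat g}S^\flat$ plus terms of order at most one. Their coefficients are analytic on $\bM$ and bounded together with all derivatives. For $k=0$ their $j$-th derivatives are $O(r^{-3-j})$.
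\end{lemma}
\begin{proof}
The inverse metrics of $g_*^E$ and $\hat g$ differ by the symmetric product of $\eta$ with the analytic vector field $N^{-2}w\,(2i\kappa\partial_\tau-w\eta)$. Each additional second order term thus contains a derivative along $\eta$, which can be exchanged for $\cL_\eta=ik$. For large $r$, the connection coefficients of the two metrics in their respective frames differ by terms of size $\ell\abs{dw}/N$, and the unit normal $N^{-1}(K-w\eta)$ acts on frame components as multiplication by $-ikw/N$. Now use \eqref{tail}.
\end{proof}

Let $\iota$ be the reflection $(t,\phi)\mapsto(-t,-\phi)$ and $\vartheta$ the reflection $\theta\mapsto\pi-\theta$. We look for solutions $(g_*+h,A)$ in the following class.

\begin{hypothesis*}[$\mathbf{H_1}$]
The real symmetric $2$-tensor $h$ is invariant under $K,\eta,\iota,\vartheta$, and
\[
\cL_KA=0,\qquad \cL_\eta A=imA,\qquad \iota^*A=\bar A,\qquad \vartheta^*A=\epsilon A.
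\]
\end{hypothesis*}

The equations \eqref{EP} respect these symmetries. In Boyer--Lindquist coordinates $A$ carries the factor $e^{i(m\varphi-\omega t)}$. Let $H^k_b$ have the squared norm $\sum_{j\le k}\int_\bM r^{2(j+b)-3}\abs{\nabla_{\hat g}^jS^\flat}^2$. For a small $\nu>0$, to be chosen later, we use the real Banach spaces
\begin{align*}
X_1&=H^6_{3/4},& X_2&=\{A:\ e^{\nu r}A,\ e^{\nu r}dA\in H^6\},\\
Y_1&=H^4_{11/4},& Y_2&=\{J:\ e^{\nu r}J,\ e^{\nu r}\delta J\in H^5\}
\end{align*}
of tensors with the symmetries of $h$ and of $A$, respectively.

Put $\check h=h-\frac12(\tr h)g_*$ and $\cD h=\dv\check h$. Let $\Delta_L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz operator. As $g_*$ is Ricci-flat, the linearized Ricci tensor is $\frac12\Delta_Lh+\frac12\cL_{\cD h}g_*$, and
\begin{equation}\label{ident}
\cD\Delta_L=\nabla^*\nabla\cD,\qquad \cD(\cL_Wg_*)=-\nabla^*\nabla W,\qquad \cD^*W=-\tfrac12(\cL_Wg_*)\check{\ }.
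\end{equation}

\begin{lemma}[harmonic vector fields]\label{lemgauge}
Let $W$ be a regular real $1$-form, invariant under $K,\eta,\iota,\vartheta$. If $\nabla^*\nabla W=0$ and $W=O(r^{1-b})$ for some $b>0$, then $W=0$.
\end{lemma}
\begin{proof}
A function $u(r,\theta)$ is harmonic for $g_*$ if and only if $\partial_r(\Delta\partial_ru)+\Delta_{S^2}u=0$. If it is regular, its $k$-th Legendre coefficient is a multiple of $P_k\bigl(\frac{r-M}{r_+-M}\bigr)$, which grows like $r^k$. So a regular harmonic function which is $o(r^2)$ has the form $c_0+c_1(r-M)\cos\theta$.

We have $(d\delta+\delta d)W=0$. Thus $\delta W$ is harmonic. It is $O(r^{-b})$ by interior estimates and therefore vanishes. By symmetry $W=W_rdr+W_\theta d\theta$, so $dW$ is a function $f$ times the area form of the $(r,\theta)$-surfaces. The equation $\delta dW=0$ says that $f\sqrt\Delta\sin\theta$ is constant, and regularity gives $f=0$. Hence $W=du$ with $u$ regular, harmonic and $o(r^2)$. Invariance under $\vartheta$ excludes $c_1\neq0$.
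\end{proof}

\begin{theorem}[nondegeneracy of Kerr]\label{thmkerr}
If $(H_0$--$H_1)$ hold, then $\Delta_L:X_1\to Y_1$ is an isomorphism.
\end{theorem}
\begin{proof}
(I) \emph{Claim: $\Delta_L$ is Fredholm of index $0$.}
On $\tau$-invariant tensors, $\nabla_{\hat g}^*\nabla_{\hat g}$ is asymptotic to the Laplacian of $\R^3$. It is therefore Fredholm from $H^k_b$ to $H^{k-2}_{b+2}$ for $0<b<1$, see \cite{Bar}. Elements of its kernel and cokernel decay and have subharmonic norm, so both spaces vanish. The operator commutes with the symmetries, and by Lemma~\ref{lemell} it differs from $\Delta_L$ by a compact operator.

(II) Let $\Delta_Lh=0$. Then $h^\flat$ is analytic, and $\nabla^jh=O(r^{-3/4-j})$ for all $j$. By \eqref{ident} and Lemma~\ref{lemgauge} we have $\cD h=0$, so $h$ solves the linearized vacuum equations. By analyticity and stationarity it extends as a solution across the future horizon. It can be continued further inward by solving the wave equation $\Delta_Lh=0$, which propagates $\cD h=0$. Thm.~\ref{thmAHW} gives $h=\dot g+\cL_Wg_*$, where $\dot g$ is a variation of the Kerr parameters. Averaging over rotations, we may assume that $W$ commutes with $K$ and $\eta$, and that $\dot g$ varies only $M$ and $a$.

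(III) \emph{Claim: $\dot g=0$.}
The term $\cL_Wg_*$ does not change the angular velocity or the surface gravity of the horizon, because $W$ commutes with both Killing fields. Neither does $h$, being regular. So $\dot\Omega=\dot\kappa=0$ along $\dot g$. With $\alpha=a/r_+$ one has $\Omega/\kappa=2\alpha/(1-\alpha^2)$ and $r_+\Omega=\alpha/(1+\alpha^2)$. Hence $\dot\alpha=\dot r_+=0$.

(IV) Now $h=\cL_Wg_*$. The Gram determinant of $K,\eta$ is $-\Delta\sin^2\theta$, and its variation along $h$ vanishes at $r=r_+$. Thus $W(r)=0$ there. On $r>r_+$ we replace $W$ by its average under $\iota$ and $\vartheta$. This removes the components along $K$ and $\eta$. The remaining components are smooth up to $r=r_+$, and the radial one vanishes there, so the new field is regular. It satisfies $\nabla^*\nabla W=-\cD h=0$ and grows sublinearly. Lemma~\ref{lemgauge} yields $W=0$, and so $h=0$.
\end{proof}

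For $g=g_*+h$, let $\Lambda(h)$ raise all indices of a tensor with $g$, lower them with $g_*$, and multiply by $dV_g/dV_{g_*}$. We study the equation
\begin{equation}\tag{$O_\mu$}\label{O}
\cG(h,A,\mu):=\begin{pmatrix}\Lambda(h)\bigl[\Ein(g)-\cT(g,A)\bigr]+\cD^*\cD h\\[2pt] \delta\bigl(\Lambda(h)dA\bigr)+\mu^2\Lambda(h)A\end{pmatrix}=0 .
\end{equation}
For tensors of equal type let $(S,S')=\re\int_\cC g_*(S,\bar S')N\,dV_\gamma$, and put $T(\mu)=\delta d+\mu^2$.

\begin{theorem}\label{thmG}
If $(H_0$--$H_1)$ hold, then $\cG$ is an analytic map from a neighborhood of $\{0\}\times(0,\infty)$ in $X_1\times X_2\times\R$ to $Y_1\times Y_2$, and:
\begin{enumerate}
\item[(a)] $\cG(0,0,\mu)=0$, and the derivative in $(h,A)$ at this point is $(h,A)\mapsto\bigl(\frac12(\Delta_Lh)\check{\ },\,T(\mu)A\bigr)$.
\item[(b)] There is an analytic function $\mathcal I(h,A,\mu)$ whose derivative in the direction $(h',A')$ is $(\cG_1,h')+2(\cG_2,A')$.
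\item[(c)] Every sufficiently small zero $(h,A)$ of $\cG(\cdot,\cdot,\mu)$ is regular and yields a solution $(g_*+h,A)$ of \eqref{EP}. Moreover, $\nabla^jh=O(r^{-3/4-j})$, and $A$ decays exponentially with all derivatives.
\end{enumerate}
Smallness in {\rm(c)} is locally uniform in $\mu$.
\end{theorem}
\begin{proof}
On a compact part of $\bM$, the map $\cG$ is given by the usual quasilinear expressions in $g^E$, $A^E$ and $(\iota^*A)^E$. For large $r$ we use the nonrotating Cartesian coordinates belonging to $(r,\theta,\varphi)$. There $h$ is independent of $t$, and $\partial_t$ acts on $A$ as $-i\omega$. Analyticity follows from the multiplication theorems in Sobolev spaces. Note that $\delta\cG_2=\mu^2\delta(\Lambda(h)A)$, so $\cG_2$ does take values in $Y_2$. Part (a) follows from \eqref{ident}.

(b) For compactly supported regular fields, $(\cG_1,2\cG_2)$ is the first variation of the action per unit time,
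\[
\int\bigl(-R_g+\abs{dA}_g^2+\mu^2\abs A_g^2\bigr)dV_g+\tfrac12(\cD h,\cD h).
\]
Its derivative is therefore symmetric. The pairing of $Y_1$ with $X_1$ is continuous since $\frac34+\frac{11}4>3$, so the symmetry persists by density. We obtain $\mathcal I$ by integrating along rays.

(c) The equation $\cG_2=0$ is the Proca equation for $g$, and it implies $\dv_g\cT=0$. By the Bianchi identity, $W=\cD h$ satisfies $\dv_g\bigl(\Lambda(h)^{-1}\cD^*W\bigr)=0$. For $h=0$ the left side is $\frac12\nabla^*\nabla W$. Hence
\[
\norm{\nabla^*\nabla W}_{H^0_{11/4}}\le C\norm h_{X_1}\norm W_{H^2_{3/4}}.
\]
On $1$-forms with the symmetries of $W$, the operator $\nabla^*\nabla$ is Fredholm between these spaces as in step (I) above, and it is injective by Lemma~\ref{lemgauge}. So $W=0$ for small $h$, and \eqref{EP} holds.

Finally $\delta_gA=0$, so $A$ and $dA$ solve wave equations for $g$. After the exchange made in Lemma~\ref{lemell}, these equations and $\cG_1=0$ have principal parts close to multiples of $\nabla^*_{\hat g}\nabla_{\hat g}$, acting on $A$, $dA$ and $\check h$. Elliptic bootstrapping gives smoothness and the decay of the derivatives.
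\end{proof}

\section{Evans function and inertia}\label{sec3}

We split a $1$-form into its restriction $\bA$ to $\cC$ and the scalar $\psi=A(K-\beta)$, where $\beta=w\eta$. In this section integrals are taken over $\cC$ against $dV_\gamma$, and $d^*$ is the codifferential of $\gamma$. On forms with $\cL_\eta\alpha=im\alpha$ the Lie derivative along $\beta$ is algebraic:
\begin{equation}\label{shift}
\cL_\beta\alpha=imw\,\alpha+dw\wedge(\eta\lrcorner\,\alpha),\qquad \abs{\cL_\beta\alpha}\le C_0N\abs\alpha .
\end{equation}
The bound holds because $w=O(\rho^2)$ at the horizon. This is where the condition $\omega=m\Omega$ enters. Since the electric part of $dA$ is $-N^{-1}(d\psi+\cL_\beta\bA)$, the quadratic form $(T(\mu)A,A)$ equals
\begin{equation}\label{Q}
Q_\mu(\bA,\psi)=\int N\bigl(\abs{d\bA}^2+\mu^2\abs\bA^2\bigr)-\int N^{-1}\bigl(\abs{d\psi+\cL_\beta\bA}^2+\mu^2\abs\psi^2\bigr).
\end{equation}
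Let $\cH_+$ and $\cH_-$ be the completions of the smooth, compactly supported $\bA$ and $\psi$ on $\cC$ with the symmetries from $(H_1)$, for the squared norms
\[
\int N\bigl(\abs\bA^2+\abs{d\bA}^2\bigr)\qquad\text{and}\qquad\int N^{-1}\bigl(\abs\psi^2+\abs{d\psi}^2\bigr).
\]
Then $Q_\mu$ is bounded on $\cH=\cH_+\oplus\cH_-$.

\begin{lemma}[density]\label{lemdense}
Every form $\alpha$ on $\cC$ with $\int N(\abs\alpha^2+\abs{d\alpha}^2)<\infty$ is a limit, in this norm, of smooth compactly supported forms with the same symmetries. Moreover $X_2\subset\cH$.
\end{lemma}
\begin{proof}
View $\alpha$ as an $L^2$-form on $\bM$. The set $\{\rho=0\}$ has codimension two, so there are cutoff functions $\zeta_j(\rho)\to1$ vanishing near it with $\norm{d\zeta_j}_{L^2}\to0$. In particular it supports no distribution in $H^{-1}_{\rm loc}$, and $d\alpha\in L^2$ holds on all of $\bM$. Cut off at infinity, mollify, and average over the symmetries, including $\tau\mapsto-\tau$. This gives smooth approximations without a $d\tau$-component, which can be multiplied by $\zeta_j$. The same cutoffs apply to regular compactly supported $A$, for which $\psi=O(\rho^2)$, and such $A$ are dense in $X_2$.
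\end{proof}

The form $Q_\mu$ is coercively negative on $\cH_-$. We may thus define the bounded quadratic form
\[
S_\mu(\bA)=\max_{\psi\in\cH_-}Q_\mu(\bA,\psi)\quad\text{on }\cH_+,\qquad n(\mu)=\ind S_\mu .
\]
The kernels of $S_\mu$ and $Q_\mu$ are isomorphic. The space $\cH_+$ does not embed compactly into $L^2_{\rm loc}$, because it contains gradients. The next lemma shows that the maximization over $\psi$ compensates for this.

\begin{lemma}[compactness]\label{lemcomp}
If $\mu_j\to\mu>\abs\omega$, and $\bA_j\rightharpoonup0$ in $\cH_+$ with $\norm{\bA_j}=1$, then $\liminf S_{\mu_j}(\bA_j)>0$.
\end{lemma}
\begin{proof}
Fix $\omega'\in(\abs\omega,\mu)$. By \eqref{tail} and \eqref{shift} there is an $R$ with $\abs{\cL_\beta\alpha}\le\omega'N\abs\alpha$ for $r\ge R$. Let $0\le\zeta(r)\le1$ be a compactly supported cutoff equal to $1$ for $r\le R$. Apply the Hodge decomposition to $\zeta\bA_j$ on the double of a large region $\{r\le R'\}\subset\bM$, with an invariant metric, and cut off again. We obtain
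\[
\zeta\bA_j=d\chi_j+\bB_j,
\]
where $\chi_j,\bB_j$ have the symmetries of $\bA_j$, are supported in a fixed compact set, and tend to $0$ weakly in $H^1(\bM)$. By Rellich's theorem they tend to $0$ in $L^2(\bM)$.

Put $\psi_j=-imw\chi_j$. Since $w=O(\rho^2)$, we have $\psi_j\in\cH_-$ and $\int N^{-1}\abs{\psi_j}^2\to0$. Moreover $\cL_\beta d\chi_j=d(imw\chi_j)=-d\psi_j$, so that
\[
d\psi_j+\cL_\beta\bA_j=\cL_\beta\bigl((1-\zeta)\bA_j\bigr)+\cL_\beta\bB_j .
\]
Consequently
\[
S_{\mu_j}(\bA_j)\ge Q_{\mu_j}(\bA_j,\psi_j)\ge\int N\bigl(\abs{d\bA_j}^2+(\mu_j^2-\omega'^2)\abs{\bA_j}^2\bigr)-o(1).\qedhere
\]
\end{proof}

For a subspace $V\subset\cH_+$ let $V^\perp=\{A\in\cH:(A,v)=0\text{ for all }v\in V\}$. It contains $\cH_-$.

\begin{proposition}[Evans function]\label{propE}
Let $I\subset(\abs\omega,\infty)$ be a compact interval. There is a finite-dimensional space $V\subset\cH_+$ of smooth compactly supported forms such that for all $\mu\in I$:
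\begin{enumerate}
\item[(a)] $S_\mu$ is coercive on $\cH_+\cap V^\perp$, and $Q_\mu$ is boundedly invertible on $V^\perp$.
\item[(b)] For each $v\in V$ there is a unique $A_\mu v\in v+V^\perp$ which is $Q_\mu$-orthogonal to $V^\perp$.
\end{enumerate}
The \emph{Evans matrix} $\bE(\mu)$ is the symmetric endomorphism of $V$ given by
\[
(\bE(\mu)v,v')=Q_\mu(A_\mu v,A_\mu v'),
\]
and $E(\mu)=\det\bE(\mu)$ is the \emph{Evans function}. Both are analytic in $\mu$.
\end{proposition}
\begin{proof}
Let $v_1,v_2,\dots$ be smooth, compactly supported and dense in $\cH_+$. If the first claim in (a) failed for every $V=\operatorname{span}\{v_1,\dots,v_k\}$, there would be $\mu_k\in I$ and unit vectors $\bA_k\perp v_1,\dots,v_k$ with $S_{\mu_k}(\bA_k)\le1/k$. Then $\bA_k\rightharpoonup0$, contradicting Lemma~\ref{lemcomp}. On $V^\perp=(\cH_+\cap V^\perp)\oplus\cH_-$ the block of $Q_\mu$ on $\cH_-$ is invertible, and so is its Schur complement $S_\mu$. This proves (a). Part (b) and analyticity follow.
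\end{proof}

\begin{theorem}[Evans function and inertia]\label{thminertia}
Let $(H_0$--$H_1)$ hold, and let $\fD$ be the set of all $\mu>\abs\omega$ for which $S_\mu$ has a nontrivial kernel.
\begin{enumerate}
\item[(a)] For $\mu\in I$ one has $\ind\bE(\mu)=n(\mu)$, and $E(\mu)=0$ if and only if $\mu\in\fD$.
\item[(b)] If $\mu>\max\{C_0,\abs\omega\}$, then $n(\mu)=0$ and $\mu\notin\fD$.
\item[(c)] $n(\mu)\to\infty$ as $\mu\searrow\abs\omega$.
\item[(d)] $\fD$ can accumulate only at $\abs\omega$, and $n$ is locally constant off $\fD$. There is a sequence $\mu_j\searrow\abs\omega$ in $\fD$ such that $n$ takes different values on the two sides of each $\mu_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) The $\cH_+$-components of the $A_\mu v$ form the $S_\mu$-orthogonal complement of $\cH_+\cap V^\perp$. On this complement $S_\mu$ is represented by $\bE(\mu)$, and on $\cH_+\cap V^\perp$ it is coercive.

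(b) By \eqref{shift}, $S_\mu(\bA)\ge Q_\mu(\bA,0)\ge\int N\bigl(\abs{d\bA}^2+(\mu^2-C_0^2)\abs\bA^2\bigr)$.

(c) Let $\bA$ be smooth with compact support. In \eqref{Q} we drop the term $-N^{-1}\abs{d\psi}^2$, integrate the mixed term by parts and complete the square in $\psi$. This gives
\[
S_\mu(\bA)\le\int N\bigl(\abs{d\bA}^2+\mu^2\abs\bA^2\bigr)-\int N^{-1}\abs{\cL_\beta\bA}^2+\mu^{-2}\int N\abs{d^*(N^{-1}\cL_\beta\bA)}^2 .
\]
Take any $k$-dimensional space of smooth $1$-forms on $\{1<r<2\}\times S^2$ with compact support and the required symmetries, and dilate it to $\{R<r<2R\}$. On the dilated space the two terms containing derivatives are at most $CR^{-2}\int N\abs\bA^2$. By \eqref{tail} and \eqref{shift},
\[
N^{-2}\abs{\cL_\beta\bA}^2=\Bigl(\omega^2+\frac{2M\omega^2}r+O(r^{-2})\Bigr)\abs\bA^2 .
\]
Hence
\[
S_\mu(\bA)\le\Bigl(\mu^2-\omega^2-\frac{M\omega^2}R+\frac C{R^2}\Bigr)\int N\abs\bA^2,
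\]
with $C$ independent of $R$ and of $\mu>\abs\omega$. Choosing $R$ large and then $\mu$ close to $\abs\omega$, we get $n(\mu)\ge k$.

(d) Choose $I$ with its right endpoint in the range of (b). The analytic function $E$ does not vanish there, so it has finitely many zeros in $I$, and $\ind\bE$ is constant between them. The left endpoint of $I$ is arbitrary. By (a), $n$ is finite everywhere, so (c) forces infinitely many jumps.
\end{proof}

\section{Bifurcation of hairy black holes}\label{sec4}

Let $I$ and $V$ be as in Prop.~\ref{propE}. We first transfer the linear theory to the spaces of Sect.~\ref{sec2}.

\begin{lemma}[admissibility]\label{lemadm}
If $\nu>0$ is small, then $(A,v)\mapsto T(\mu)A-v$ is an isomorphism from $(X_2\cap V^\perp)\times V$ onto $Y_2$ for every $\mu\in I$.
\end{lemma}
\begin{proof}
Injectivity follows from $X_2\subset\cH$ and Prop.~\ref{propE}(a). Let $f(r)$ be smooth, zero on a region $\{r\le R\}$ containing the supports of all $v\in V$, and equal to $r$ for large $r$. The form $Q_\mu(e^{-\nu f}\,\cdot\,,e^{\nu f}\,\cdot\,)$ differs from $Q_\mu$ by $O(\nu)$ in norm. For small $\nu$ it is therefore invertible on $V^\perp$. Given $J\in Y_2$, we obtain $A\in V^\perp$ with $e^{\nu f}A\in\cH$ and $v\in V$ such that $T(\mu)A=J':=J+v$ weakly.

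By Lemma~\ref{lemdense} all regular compactly supported test fields with the symmetries of $A$ are allowed. As $T(\mu)$ commutes with these symmetries, the equation holds in the sense of distributions on $\bM$. It implies $\mu^2\delta A=\delta J'$, and hence
\[
(\delta d+d\delta+\mu^2)A=J'+\mu^{-2}d\delta J',\qquad(\delta d+d\delta+\mu^2)dA=dJ'.
\]
Both right sides lie in $e^{-\nu r}H^4$. Lemma~\ref{lemell} and interior elliptic estimates give $A\in X_2$.
\end{proof}

\begin{theorem}[black holes with Proca hair]\label{thmhair}
Let $(H_0)$ hold, and let $\mu_j\searrow\abs m\Omega$ be the sequence from Thm.~\ref{thminertia}(d). For each $j$ there are $\nu,s_0>0$ and an analytic curve
\[
[0,s_0)\ni s\mapsto(h_s,A_s,\mu(s))\in X_1\times X_2\times\R,\qquad(h_0,A_0,\mu(0))=(0,0,\mu_j),
\]
such that $(g_s,A_s)$, with $g_s=g_*+h_s$, is a smooth solution of the Einstein--Proca equations with mass $\mu(s)$. For $s>0$ it has the following properties:
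\begin{enumerate}
\item[(a)] $g_s$ is stationary, axisymmetric and asymptotically flat. It extends smoothly to a bifurcate Killing horizon with spherical cross sections, surface gravity $\kappa$ and angular velocity $\Omega$.
\item[(b)] $A_s\neq0$ is smooth up to this horizon and decays exponentially. It depends on the Boyer--Lindquist coordinates $t,\varphi$ through the factor $e^{im(\varphi-\Omega t)}$.
\item[(c)] $g_s$ is not Ricci-flat. In particular, it is not isometric to a Kerr metric.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $I$ with $\mu_j$ in its interior, and then $V$ and $\nu$ as above.

(I) \emph{Reduction.} For small $v\in V$ and $\mu\in I$ consider the problem
\[
\cG_1(h,A,\mu)=0,\qquad\cG_2(h,A,\mu)\in V,\qquad A\in v+V^\perp .
\]
Its linearization at $0$ is invertible by Thms.~\ref{thmG}(a) and \ref{thmkerr} and Lemma~\ref{lemadm}. The implicit function theorem provides a unique small solution $(h(v,\mu),A(v,\mu))$, which is analytic and vanishes for $v=0$. The small zeros of $\cG$ correspond to the zeros of
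\[
\Phi(v,\mu)=\cG_2\bigl(h(v,\mu),A(v,\mu),\mu\bigr)\in V .
\]

(II) \emph{Claim: $\Phi(\cdot,\mu)$ is a gradient, and $D_v\Phi(0,\mu)=\bE(\mu)$.}
Put $\Psi(v,\mu)=\frac12\mathcal I(h(v,\mu),A(v,\mu),\mu)$. Since $\cG_1=0$ and $D_vA\,v'\in v'+V^\perp$, Thm.~\ref{thmG}(b) gives $D_v\Psi\,v'=(\Phi,v')$. At $v=0$ the form $B=D_vA\,v'$ satisfies $T(\mu)B\in V$, so that $B=A_\mu v'$ by Prop.~\ref{propE}(b). Hence
\[
(D_v\Phi(0,\mu)v',v'')=Q_\mu(A_\mu v',v'')=(\bE(\mu)v',v'').
\]

(III) By Thm.~\ref{thminertia}, the matrices $\bE(\mu_j\pm\varepsilon)$ are invertible and have different Morse indices for all small $\varepsilon>0$. Thm.~\ref{thmgrad} shows that $(0,\mu_j)$ lies in the closure of the semianalytic set $\{\Phi=0,\ v\neq0\}$. The curve selection lemma \cite{Loj} yields an analytic curve $(v(s),\mu(s))$ which starts at $(0,\mu_j)$ and lies in this set for $s>0$.

(IV) By Thm.~\ref{thmG}(c) the corresponding fields are regular and solve the Einstein--Proca equations with the stated decay. This gives (a) and (b), where $A_s\neq0$ because $v(s)\neq0$. The energy density $\cT(e_0,e_0)$ for a unit timelike vector $e_0$ is positive wherever $A_s\neq0$. Thus $\Ein(g_s)\neq0$, which proves (c).
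\end{proof}

\begin{corollary}[fixed field mass]
Fix $\mu>0$, $m\neq0$ and a ratio $a/M\in(0,1)$. Then infinitely many Kerr metrics with this ratio are endpoints of curves of hairy black holes solving \eqref{EP}. Near the endpoint, each of these black holes has the same mass and angular momentum as some subextremal Kerr black hole.
\end{corollary}
\begin{proof}
The scaling $(g,A,\mu)\mapsto(\lambda^2g,\lambda A,\mu/\lambda)$ preserves solutions. Apply it with $\lambda=\mu(s)/\mu$. The limiting Kerr masses $M\mu_j/\mu$ are distinct. By the field equations, the ADM mass and the Komar angular momentum are integrals over a fixed sphere plus volume integrals which depend continuously on $(h,A)\in X_1\times X_2$. So they stay in the subextremal range for small $s$.
\end{proof}

\begin{remark}[parity]
By Lemma~\ref{lemadm}, $V$ is transversal to the range of every $T(\mu)$, $\mu\in I$. The reduction property \cite[Lemma~A.2]{PS} shows that the parity of $T$ on an interval $[\mu',\mu'']\subset I$ with endpoints outside $\fD$ is
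\[
\sgn E(\mu')\cdot\sgn E(\mu'')=(-1)^{n(\mu')-n(\mu'')}.
\]
This is the counterpart of \cite[Thm.~3.6]{PS}. We cannot exclude even jumps of $n$, which is why we work with the inertia.
\end{remark}

\section{Superradiant instability}\label{sec5}

We now consider the linear Proca equation on the Kerr exterior. We keep $\cL_\eta A=imA$ and $\vartheta^*A=\epsilon A$, but drop the other two conditions on $A$ in $(H_1)$. This complexifies the spaces of Sect.~\ref{sec3}. The Hermitian extension of $S_\mu$ has the same index and nullity as $S_\mu$.

In terms of $\bP=N^{-1}(\partial_t\bA-\cL_\beta\bA-d\psi)$, the Proca equation is equivalent to $\psi=\mu^{-2}Nd^*\bP$ together with
\begin{equation}\label{ham}
\begin{aligned}
\partial_t\bA&=N\bP+\mu^{-2}d(Nd^*\bP)+\cL_\beta\bA,\\
\partial_t\bP&=-d^*(Nd\bA)-\mu^2N\bA-\cL_\beta^*\bP,
\end{aligned}
\end{equation}
where $\cL_\beta^*$ is the adjoint in $L^2(\cC,\gamma)$. Let $\cK$ be the Hilbert space of pairs $u=(\bA,\bP)$ with finite \emph{energy}
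\[
\norm u^2=\int N\bigl(\abs{d\bA}^2+\mu^2\abs\bA^2+\abs\bP^2+\mu^{-2}\abs{d^*\bP}^2\bigr).
\]
Smooth compactly supported pairs are dense in $\cK$, by Lemma~\ref{lemdense} applied to $\bA$ and $*_\gamma\bP$. The system \eqref{ham} is Hamiltonian for the bounded form
\[
H(u)=\norm u^2+2\re\int\gamma(\bP,\overline{\cL_\beta\bA}).
\]

The Kerr exterior is globally hyperbolic with Cauchy surface $\cC$. Smooth compactly supported data thus have smooth solutions with compact support at each time \cite{Fur}, and these conserve $H$. The terms in \eqref{ham} without $\cL_\beta$ do not contribute to $\frac d{dt}\norm u^2$. The remaining ones define a bounded operator on $\cK$. Indeed, $\cL_\beta$ commutes with $d$ and is bounded by \eqref{shift}, and $-\cL_\beta^*=*_\gamma^{-1}\cL_\beta*_\gamma$. Hence the solution operators extend to a strongly continuous group $e^{-it\mathcal A}$ on $\cK$ preserving $H$. An eigenvector of $\mathcal A$ with eigenvalue $\sigma$ gives a finite energy solution with $\cL_KA=-i\sigma A$. It is smooth in $r>r_+$, by the argument of Lemma~\ref{lemell}.

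\begin{lemma}[no real modes]\label{lemreal}
$\mathcal A$ has no eigenvalue $\sigma\in\R\setminus\{0\}$.
\end{lemma}
\begin{proof}
Let $A$ be a corresponding solution and $\alpha$ one of the forms $A,F,*F,*A$. Then $d\alpha$ is a constant multiple of another of them, and $\int N\abs\alpha^2<\infty$. Cartan's formula reads
\begin{equation}\label{cartan}
-i\sigma\alpha=K\lrcorner\,d\alpha+d(K\lrcorner\,\alpha).
\end{equation}
We work in a Kruskal chart \eqref{kruskal} around the bifurcation sphere. Let $\chi_j$ be a function of $\rho$ which equals $0$ for $\rho\le2^{-j}$ and $1$ for $\rho\ge2^{1-j}$, with $\abs{d\chi_j}\le C/\rho$. Extend $\chi_j\alpha$ by zero outside the wedge $\{x_1>\abs{x_0}\}$.

(I) \emph{Claim: $\chi_j\,K\lrcorner\,\alpha$ converges, and $d\chi_j\wedge(K\lrcorner\,\alpha)\to0$, as distributions.}
Near the horizon $\abs K\le C\rho$, and the spacetime volume is comparable to $\rho\,d\rho\,dt\,dV_{S^2}$. The function $y(\rho)=\norm{K\lrcorner\,\alpha}_{L^2(S^2)}$, computed from frame components, is independent of $t$ because $\sigma$ is real. Finite energy gives $\int_0^1y^2\,d\rho/\rho<\infty$. A test form $B$ on the chart satisfies $\abs B\le Ce^{\kappa\abs t}$ in the wedge and vanishes there unless $\rho e^{\kappa\abs t}\le C$. Thus $\int\abs B\,dt\le C/\rho$, and
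\begin{gather*}
\int\abs{K\lrcorner\,\alpha}\abs B\,dV\le C\int_0^Cy\,d\rho<\infty,\\
\int\abs{d\chi_j}\abs{K\lrcorner\,\alpha}\abs B\,dV\le C\int_{2^{-j}}^{2^{1-j}}y\,\frac{d\rho}\rho\to0 .
\end{gather*}

(II) From \eqref{cartan} we get
\begin{align*}
-i\sigma\chi_j\alpha&=\chi_j\,K\lrcorner\,d\alpha+d(\chi_j\,K\lrcorner\,\alpha)-d\chi_j\wedge(K\lrcorner\,\alpha),\\
-i\sigma\,d\chi_j\wedge\alpha&=d\chi_j\wedge(K\lrcorner\,d\alpha)-d\bigl(d\chi_j\wedge(K\lrcorner\,\alpha)\bigr).
\end{align*}
As $\sigma\neq0$, step (I) shows that $\chi_j\alpha$ converges and $d\chi_j\wedge\alpha\to0$. Therefore $\tilde A=\lim\chi_jA$ is a distributional solution of the Proca equation on the whole chart. It is supported in $\{x_1\ge\abs{x_0}\}$ and equals $A$ in the open wedge.

(III) It follows that $\delta\tilde A=0$ and $(\nabla^*\nabla+\mu^2)\tilde A=0$. This system has analytic coefficients, and $\{x_1=0\}$ is noncharacteristic at the bifurcation sphere. By Holmgren's theorem \cite[Thm.~5.3.1]{Hor}, $\tilde A$ vanishes near that sphere. Hence $A=0$ for $r$ close to $r_+$ and all $t$. The hypersurfaces of constant $r>r_+$ are noncharacteristic too, and Holmgren's theorem gives $A=0$ everywhere.
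\end{proof}

\begin{theorem}[inertia and instability]\label{thminst}
Let $(H_0)$ hold, and let $\mu>\abs m\Omega$ with $\mu\notin\fD$.
\begin{enumerate}
\item[(a)] $\mathcal A$ has exactly $n(\mu)$ eigenvalues with $\im\sigma>0$, counted with algebraic multiplicity.
\item[(b)] If $n(\mu)\ge1$, then there is a smooth solution of the Proca equation with compactly supported data on $\cC$ such that $\norm{u(t)}\ge ce^{ct}$ for some $c>0$ and all $t\ge0$.
\end{enumerate}
In particular, there is a $\mu_*>\abs m\Omega$ such that the Proca equation is exponentially unstable for all $\mu\in(\abs m\Omega,\mu_*)\setminus\fD$. The number of growing modes tends to infinity as $\mu\searrow\abs m\Omega$.
\end{theorem}
\begin{proof}
(I) \emph{Claim: $(\cK,H)$ is a Pontryagin space with $n(\mu)$ negative squares.}
Given $\bA\in\cH_+$, let $\psi$ be the maximizer in the definition of $S_\mu(\bA)$, and put $\bP_\bA=-N^{-1}(d\psi+\cL_\beta\bA)$. The Euler--Lagrange equation for $\psi$ is $d^*\bP_\bA=\mu^2\psi/N$. So $\bP_\bA$ has finite energy and depends boundedly on $\bA$. For smooth compactly supported $\bP'$ we have
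\[
H\bigl((\bA,\bP_\bA),(0,\bP')\bigr)=\int\bigl(-\gamma(d\psi,\bar\bP')+\psi\,d^*\bar\bP'\bigr)=0,
\]
and by density this holds for all $\bP'$ of finite energy. Since $\norm{(0,\bP_\bA)}^2$ is the second integral in \eqref{Q}, we obtain
\[
H(\bA,\bP)=S_\mu(\bA)+\norm{(0,\bP-\bP_\bA)}^2 .
\]
By Prop.~\ref{propE}(a) and $\mu\notin\fD$, the form $S_\mu$ is boundedly invertible, and the claim follows.

(II) The group $e^{-it\mathcal A}$ is $H$-unitary, so $\mathcal A$ is $H$-selfadjoint. If $\mathcal Au=0$, then the right sides of \eqref{ham} vanish. This means $H(u,u')=0$ for all smooth compactly supported $u'$, whence $u=0$. Together with Lemma~\ref{lemreal} we see that $\mathcal A$ has no real eigenvalue. Thm.~\ref{thmpont} now gives (a).

(III) If $n(\mu)\ge1$, Thm.~\ref{thmpont} applied to $-\mathcal A$ yields an eigenvector $u_-$ whose eigenvalue has imaginary part $-c_1<0$. Choose smooth compactly supported data with $H(u(0),u_-)\neq0$. Conservation of $H$ gives $\abs{H(u(t),u_-)}=e^{c_1t}\abs{H(u(0),u_-)}$, which proves (b). The final assertions follow from Thm.~\ref{thminertia}(c).
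\end{proof}

\section{Outlook and comparison}\label{sec6}

\subsection*{Comparison with the scalar case}
The proof of instability in \cite{SR} separates variables and perturbs a real mode into the upper half plane. The construction in \cite{CSR} works with the reduced Einstein equations on the orbit space. Here the inertia of $\bE$ replaces the analysis of an individual mode, and the manifold $\bM$ takes care of regularity at the horizon and on the axis.

\subsection*{Global branches}
The curves in Thm.~\ref{thmhair} are local. Numerically they continue to horizonless Proca stars \cite{HRR,San}. We do not prove this, and we do not determine the stability of the hairy black holes.

\subsection*{Remaining parameters}
Thm.~\ref{thminst} does not cover $\mu\le\abs m\Omega$, where instability is also expected but $H$ has infinite index. Extremal black holes are excluded throughout, since $\bM$ is defined by means of $\kappa>0$.

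\appendix
\section{Results from the literature}\label{appA}

The first result is the stationary case of the mode analysis of Andersson, H\"afner and Whiting. Its axisymmetric version goes back to Carter \cite{Car}.

\begin{theorem}[stationary perturbations of Kerr, \cite{AHW}]\label{thmAHW}
Let $0<a<M$, and let $r_0$ lie between the two zeros of $\Delta$. Let $h$ be a smooth solution of the linearized vacuum equations on the region $r\ge r_0$ of ingoing Kerr coordinates. Suppose that $h$ is invariant under the asymptotic time translation, and that $\nabla^jh=O(r^{-b-j})$ for some $b\in(0,1)$ and all $j$. Then $h=\dot g+\cL_Wg_*$. Here $\dot g$ is the derivative of the Kerr family along a variation of mass and spin vector, and $W$ is a smooth, time-independent vector field on that region with $W=O(r^{1-b'})$ for some $b'>0$.
\end{theorem}

\begin{theorem}[bifurcation of critical points, \cite{FPR}]\label{thmgrad}
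Let $V$ be a Euclidean space and $\Psi$ a $C^2$-function on a neighborhood of $\{0\}\times[\mu',\mu'']$ in $V\times\R$, with $D_v\Psi(0,\mu)=0$ for all $\mu$. Suppose that the Hessians $D_v^2\Psi(0,\mu')$ and $D_v^2\Psi(0,\mu'')$ are nondegenerate and have different Morse indices. Then for some $\mu\in(\mu',\mu'')$ the point $(0,\mu)$ is a limit of solutions of $D_v\Psi=0$ with $v\neq0$.
\end{theorem}

\begin{theorem}[Pontryagin, \cite{Pon,Bog}]\label{thmpont}
Let $\mathcal A$ be a selfadjoint, possibly unbounded, operator in a Pontryagin space with $n$ negative squares. Then its domain contains an $n$-dimensional nonpositive invariant subspace on which all eigenvalues satisfy $\im\sigma\ge0$. The algebraic multiplicities of all eigenvalues with $\im\sigma>0$ add up to at most $n$.
\end{theorem}

\end{document}
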